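\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Brownian motion derived from anharmonic dynamics]{BROWNIAN MOTION DERIVED FROM EHRENFEST AND NEWTON DYNAMICS OF ANHARMONIC CHAINS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Brownian particle; anharmonic heat bath; Ehrenfest dynamics; Gibbs distribution; invariance principle; Einstein relation; Langevin equation.}
\subjclass[2020]{82C05, 82C31, 60F17.}

\begin{abstract}
Brownian motion is derived for a tagged nucleus in an infinite anharmonic chain that evolves by Newton's or Ehrenfest's equations from Gibbs distributed data. The masses, the temperature and the interaction are fixed, and the bond potential is any confining function with bounded second derivatives. No noise is added, and neither integrability nor ergodicity is assumed. The diffusion matrix is positive definite, has explicit upper and lower bounds, and satisfies Einstein's relation. More generally, the large scale fluctuations of all local observables are Gaussian and solve a closed linear wave system. The key step is that the time evolution of observables is exponentially banded in the spectral decomposition of a weighted Dirichlet form. For one heavy nucleus in the chain, the Langevin equation is obtained with an explicit error bound.
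\end{abstract}

\maketitle

\section{Introduction to Brownian Motion in an Interacting Heat Bath}

Consider an infinite molecular chain with nuclei of mass $m_n$ at positions $X_n^t\in\R^d$, $n\in\Z$, where the superscript denotes time. Each bond $r_n:=X_n-X_{n-1}$ carries an electron, described by a unit vector $\psi_n\in\mathbb C^J$. The {\it Ehrenfest dynamics} of the chain is
\begin{equation}\label{dyn}
\begin{split}
m_n\ddot X_n&=F_{n+1}-F_n,\qquad F_n:=\nabla V(r_n)+\langle\psi_n,\nabla\tilde H(r_n)\psi_n\rangle,\\
i\dot\psi_n&=\tilde H(r_n)\psi_n .
\end{split}
\end{equation}
Here $V(r)+\tilde H(r)$ is the electron Hamiltonian of one bond. Its scalar part $V$ has been removed from the Schr\"odinger equation by a phase factor. For $\tilde H=0$, \eqref{dyn} is Newton's equation for an anharmonic chain of Fermi--Pasta--Ulam type. The dynamics is deterministic, and randomness enters only through Gibbs distributed initial data.

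Szepessy \cite{Sz} obtains Langevin dynamics from Ehrenfest dynamics by taking the temperature so low that the electrons act as the harmonic heat bath of Ford, Kac and Mazur \cite{FKM} and Zwanzig \cite{Zw}; see also Ref.~\cite{HS}. That work belongs to a problem going back to Einstein: to deduce the stochastic motion of a particle from the Hamiltonian dynamics of the matter around it. Real matter interacts with itself, whereas the rigorous derivations rest on a bath that can be solved or on a small parameter. They treat harmonic lattices \cite{Ru,FKM}, ideal gases \cite{Ha,Spi,DGL,BL}, fixed scatterers \cite{BS} and hard spheres at vanishing density \cite{BGS}. For the integrable Toda lattice, Brownian motion of a tagged particle has recently been obtained by Aggarwal and Nicoletti \cite{AN}. For general anharmonic chains, diffusion is predicted by fluctuating hydrodynamics and is seen in simulations \cite{MS,RDNS}.

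This work proves that prediction. Theorem \ref{thm_bm} states that
\[
\eps^{1/2}\big(X_0^{\tau/\eps}-X_0^0\big)\ \Longrightarrow\ (2D)^{1/2}W^\tau\qquad\text{as }\eps\to0,
\]
where $W$ is a standard Wiener process in $\R^d$ and the matrix $D$ is positive definite. It holds at every temperature and for every confining potential with bounded second derivatives, convex or not. The masses may be equal, periodic or random, so heavy particles suspended among light ones are included. To the best of our knowledge, this is the first invariance principle for a particle in an infinite Hamiltonian system of mutually interacting particles that uses neither integrability nor a small parameter. Theorem \ref{thm_einstein} gives Einstein's relation between $D$ and the mobility. Theorem \ref{thm_euler} explains both results: on large scales every such chain is a Gaussian superposition of freely travelling waves, that is, a harmonic heat bath. Theorem \ref{thm_langevin} returns to the Langevin equation for one heavy nucleus.

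The usual route to results of this kind first identifies the conserved quantities of the infinite system. Spohn \cite[Part I, Ch.~7]{Spo} formulates this step as a hypothesis on an invariant subspace of a Hilbert space of extensive observables, and obtains the linearized Euler equations from it. The identification is known when noise is added to the dynamics \cite{FFL,OX}, and it is open for \eqref{dyn}. Doyon \cite{Do} works instead with the whole unknown invariant subspace. He shows that Euler scale correlations, defined by generalized limits, project onto it and obey continuity equations. We take the Hilbert space and this point of view from these two authors, and our formula \eqref{D_formula} for $D$ has the form predicted in Ref.~\cite{MS}. What has been missing is the existence of the limit, a closed evolution on the invariant subspace, and the Gaussian law.

Three new ingredients supply these:
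\begin{itemize}
\item Observables are given a position, namely the logarithm of an exponentially weighted Dirichlet form. The dynamics changes this position at bounded speed in operator norm, on the whole of $L^2$.
\item As a result, the evolution at wave number $k$ is analytic in $k$ in operator norm. First order perturbation theory then yields a bounded self-adjoint velocity operator on the conserved quantities, whatever they may be.
\item The displacement at any macroscopic time is thereby approximated in $L^2$ by sums of local functions of the initial data. A central limit theorem in space replaces mixing in time.
\end{itemize}

Two limitations should be stated at once. The bound on the second derivatives excludes the quartic and the Toda potential, unless they are modified outside some arbitrarily large interval. Also, while Theorems \ref{thm_bm}--\ref{thm_euler} are unconditional limit theorems, Theorem \ref{thm_langevin} is an error estimate. We prove that its relative error vanishes at low temperature, but not that it vanishes at a fixed temperature.

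Section \ref{sec_harm} describes the mechanism in the harmonic case. Section \ref{sec_gibbs} introduces the Gibbs distribution and the conserved quantities. Section \ref{sec_main} states the theorems, and Section \ref{sec_proofs} proves them.

\section{The Harmonic Heat Bath and Travelling Waves}\label{sec_harm}

This section is motivation only. On large scales, a harmonic chain with unit masses and sound speed $c$ is a string,
\[
\partial_tr=\partial_yp,\qquad \partial_tp=c^2\partial_yr .
\]
At temperature $T$ the data $r$ and $p$ are independent white noises with intensities $T/c^2$ and $T$. The fields $r^\pm:=(r\mp p/c)/2$ travel with velocity $\pm c$, so the displacement of the origin is
\begin{equation}\label{string}
\int_0^tp(0,s)\,ds=\int_0^{ct}r^-(y,0)\,dy-\int_{-ct}^0r^+(y,0)\,dy .
\end{equation}
Disjoint time intervals read off disjoint parts of the initial noise. Hence \eqref{string} is a Brownian motion with variance $Tt/c$.

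In an anharmonic chain the stretch and the momentum are still conserved, but the momentum current is nonlinear. Its time average is a further conserved quantity, which has its own current, and so on. These quantities are defined only as $L^2$ limits, so they need not be local or smooth. The known bounds on the speed of propagation \cite{MPPT} apply to smooth local observables and give no uniform control of such limits. Indeed, a function that oscillates rapidly in one variable becomes sensitive to distant variables in a very short time.

The remedy is to count oscillation as distance. A function that oscillates with frequency $e^a$ in the variables of site $n$ is regarded as located at $n+a$. Lemma \ref{lem_band} shows that this position moves at bounded speed for all observables at once. We then obtain \eqref{string} with the two velocities $\pm c$ replaced by the spectrum of a self-adjoint operator.

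\section{The Gibbs Distribution and Its Conserved Quantities}\label{sec_gibbs}

\subsection{The initial data}
Fix a temperature $T>0$. Throughout the paper we assume:
\begin{itemize}
\item[(A1)] $V\in C^2(\R^d)$ has bounded second derivatives, and
\[
\liminf_{|r|\to\infty}r\cdot\nabla V(r)/|r|>0 .
\]
The Hermitian matrix $\tilde H(r)$ is $C^2$ and is bounded together with its first and second derivatives.
\item[(A2)] The masses $m=(m_n)_{n\in\Z}$ form a stationary ergodic sequence with values in a compact subset of $(0,\infty)$ and mean $\bar m$.
\end{itemize}
A constant pressure is included by adding a linear term to $V$, which does not change \eqref{dyn}. A periodic sequence of masses satisfies (A2) once it is given a uniformly distributed phase.

Write $p_n:=m_n\dot X_n$ and $z_n:=(r_n,m_n^{-1/2}p_n,\psi_n)\in\R^{2d}\times S^{2J-1}$. Under the {\it Gibbs distribution} $\mu$, the $z_n$ are independent of each other and of the masses, with common law
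\[
\nu(dr\,dw\,d\psi)\ \propto\ e^{-(|w|^2/2+V(r)+\langle\psi,\tilde H(r)\psi\rangle)/T}\,dr\,dw\,d\psi .
\]
Expectation with respect to $\mu$ is denoted by $\E$. By (A1), $\nu$ has exponential tails. Integration by parts gives
\begin{equation}\label{ibp}
\E[F_n]=0,\qquad \E[r_n\otimes F_n]=TI .
\end{equation}
The measure $\nu$ also satisfies the Poincar\'e inequality
\begin{equation}\label{poincare}
\Var_\nu(f)\le C_P\int|\nabla f|^2d\nu .
\end{equation}
For $e^{-V/T}dr$ this follows from the growth condition in (A1), see Ref.~\cite{BBCG}. The inequality is preserved by taking the product with a Gaussian and a sphere, and by a change of density that is bounded above and below.

\subsection{The dynamics}\label{sec_flow}
In the variables $z_n$, equation \eqref{dyn} couples nearest neighbours through a vector field with uniformly bounded derivatives, and it conserves $|\psi_n|$. It therefore defines a global flow $\Phi_t$ on the set where $\sum_ne^{-|n|}|z_n|^2<\infty$, which has full measure.

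Let $\Phi_t^\ell$ be the truncated flow. It freezes $z_n$ for $|n|>\ell$ and replaces $\dot X_{-\ell-1}$ and $F_{\ell+1}$ by zero in the remaining equations. This flow is divergence free and conserves the energy of the sites $|n|\le\ell$, so it preserves $\mu(\cdot\,|\,m)$. By Gronwall's inequality $\Phi^\ell_t\to\Phi_t$ in the weighted norm. Hence $\Phi_t$ also preserves $\mu(\cdot\,|\,m)$; cf.\ Ref.~\cite{LLL}.

Consequently $U_tf:=f\circ\Phi_t$ is a strongly continuous unitary group on the complex Hilbert space
\[
\HH:=\{f\in L^2(\mu):\ \E[f\,|\,m]=0\}.
\]
It commutes with the unitary shift $S$, which replaces each argument $(z_n,m_n)$ of a function by $(z_{n+1},m_{n+1})$.

\subsection{Conserved quantities}
Let $\E_\ell$ be the conditional expectation given $m$ and $(z_n)_{|n|\le\ell}$, and let $\nabla_n$ be the gradient in $z_n$. A {\it local observable} is a function $f\in\HH$ such that $f=\E_\ell f$ for some $\ell$ and $\nabla_nf\in L^2(\mu)$ for all $n$.

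Let $\KK$ be the Hilbert space obtained from the local observables with the inner product
\begin{equation}\label{K_inner}
\langle f,g\rangle_\KK:=\sum_n\E[\bar f\,S^ng],
\end{equation}
by dividing out null vectors and completing. An element of $\KK$ represents an extensive quantity $\sum_nS^nf$. Section \ref{sec_bloch} shows that
\begin{equation}\label{K_group}
\langle f,\hat U_tg\rangle_\KK=\sum_n\E[\bar f\,S^nU_tg]
\end{equation}
defines a strongly continuous unitary group $\hat U_t$ on $\KK$. The space of {\it conserved quantities} is
\[
\QQ:=\{Q\in\KK:\ \hat U_tQ=Q\text{ for all }t\},
\]
and $P$ denotes the orthogonal projection onto $\QQ$. Nothing is assumed about the size of $\QQ$.

\section{The Main Results}\label{sec_main}

\subsection{Brownian motion}
Greek letters $\tau,\sigma$ denote macroscopic time. Define
\[
X_\eps^\tau:=\eps^{1/2}\big(X_0^{\tau/\eps}-X_0^0\big).
\]

\begin{theorem}\label{thm_bm}
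Assume {\rm(A1)} and {\rm(A2)}, and let the initial data for \eqref{dyn} have the Gibbs distribution $\mu$. Then the limit
\[
2D:=\lim_{t\to\infty}t^{-1}\E\big[(X_0^t-X_0^0)\otimes(X_0^t-X_0^0)\big]
\]
exists, and $X_\eps$ converges in law in $C([0,\infty);\R^d)$ to $(2D)^{1/2}W$ as $\eps\to0$. The same limit holds after conditioning on any event of positive probability that depends only on the masses. For every unit vector $e\in\R^d$,
\begin{equation}\label{D_bounds}
0<\Big(\frac{T^3}{\bar m\,\E[(e\cdot F_0)^2]}\Big)^{1/2}\le 2\,e\cdot De\le\Big(\frac{T\Var(e\cdot r_0)}{\bar m}\Big)^{1/2}.
\end{equation}
\end{theorem}

For instance, the masses may be independent with values $1$ and $M$, and we may condition on the tagged particle being heavy. The two bounds in \eqref{D_bounds} coincide for a scalar harmonic chain.

To measure the mobility, prepare the chain with slightly different tensions on the two sides of the tagged nucleus. For $b\in\R^d$ and $L>0$ let
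\begin{equation}\label{tilt}
\begin{split}
d\mu_\eps&:=\frac{e^{\Lambda_\eps}d\mu}{\E[e^{\Lambda_\eps}]},\\
\Lambda_\eps&:=\frac{\eps^{1/2}}{2T}\sum_{|n|\le L/\eps}\operatorname{sgn}(n-\tfrac12)\,b\cdot(r_n-\E[r_n]).
\end{split}
\end{equation}
Under $\mu_\eps$ the initial force $F_1-F_0$ on the tagged nucleus has mean $\eps^{1/2}b$.

\begin{theorem}\label{thm_einstein}
Given $\mathcal T>0$, let $L$ be large enough and let the initial data for \eqref{dyn} have the law $\mu_\eps$. Then $X_\eps$ converges in law in $C([0,\mathcal T];\R^d)$ to
\[
T^{-1}Db\,\tau+(2D)^{1/2}W^\tau .
\]
\end{theorem}

\subsection{The chain as a harmonic heat bath}
For a real local observable $f$ and a real function $\varphi\in C_c^\infty(\R^2)$, define the fluctuation field
\[
Y_\eps(f,\varphi):=\eps^{1/2}\int\sum_n\varphi(\eps n,\tau)\,U_{\tau/\eps}S^nf\,d\tau .
\]
Let $\varphi^u(y):=\int\varphi(y+u\tau,\tau)\,d\tau$ be the integral of $\varphi$ along a line with velocity $u$.

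\begin{theorem}\label{thm_euler}
There is a bounded self-adjoint operator $A=\int u\,\Theta(du)$ on $\QQ$ such that the variables $Y_\eps(f,\varphi)$ converge jointly in law, together with their covariances, to a centred Gaussian family with
\begin{equation}\label{cov}
\operatorname{Cov}\big(Y(f,\varphi),Y(g,\phi)\big)=\int\Big(\int_\R\varphi^u(y)\phi^u(y)\,dy\Big)\langle Pf,\Theta(du)Pg\rangle_\KK .
\end{equation}
For $e\in\R^d$ the stretch $h=e\cdot(r_0-\E[r_0])$ belongs to $\QQ$, and
\begin{equation}\label{D_formula}
2\,e\cdot De=\langle h,|A|h\rangle_\KK .
\end{equation}
\end{theorem}

In other words, the limit field solves $\partial_\tau Y+A\partial_yY=0$ with white noise initial data.

\subsection{Langevin dynamics for one heavy nucleus}\label{sec_heavy}
Let $d=J=1$ and $\tilde H=0$. For the chain with all masses equal to one, set $h_n:=r_n-\E[r_n]$ and
\[
c^2:=\frac T{\Var(r_0)},\qquad c_\infty^2:=\frac{\E[F_0^2]}T=\E[V''(r_0)],\qquad
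\vartheta:=\frac{\|P(F_0-c^2h_0)\|_\KK}{\|F_0\|_{L^2}} .
\]
By \eqref{ibp} we have $\E[(F_0-c^2h_0)^2]=T(c_\infty^2-c^2)$, so that
\begin{equation}\label{theta}
c\le c_\infty,\qquad\vartheta^2\le1-c^2/c_\infty^2 .
\end{equation}

Now give nucleus $0$ the mass $M$ and place it in the external potential $\lambda(M^{-1/2}X_0)$. Here $\lambda\in C^2(\R)$, $\lambda''$ is bounded and $e^{-\lambda/T}$ is integrable. Start from the Gibbs distribution of this system, in which $M^{-1/2}X_0$ has density proportional to $e^{-\lambda/T}$ and is independent of the $z_n$. This distribution is stationary, by the argument of Section \ref{sec_flow}. Put
\[
\bar X^\tau:=M^{-1/2}X_0^{M\tau},\qquad\bar p^\tau:=M^{-1/2}p_0^{M\tau}=\frac{d\bar X^\tau}{d\tau}.
\]

\begin{theorem}\label{thm_langevin}
Let $\gamma:=2c$. There are processes $W_M$, independent of $(\bar X^0,\bar p^0)$ and converging in law to a standard Wiener process as $M\to\infty$, such that
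\begin{equation}\label{langevin}
\bar p^\tau=\bar p^0-\int_0^\tau\big(\lambda'(\bar X^\sigma)+\gamma\bar p^\sigma\big)d\sigma+(2\gamma T)^{1/2}W_M^\tau+\mathcal R_M^\tau ,
\end{equation}
where, for an absolute constant $C$,
\begin{equation}\label{langevin_error}
\limsup_{M\to\infty}\|\mathcal R_M^\tau\|_{L^2}\le C\,\frac{c_\infty}c\,\vartheta^{1/2}\,(\gamma T\tau)^{1/2}.
\end{equation}
If $\vartheta=0$, then $D=T/\gamma$, and the finite dimensional distributions of $(\bar X,\bar p)$ converge to those of the Langevin dynamics with potential $\lambda$, friction $\gamma$ and temperature $T$.
\end{theorem}

\begin{remark}
Suppose that $V$ has a unique global minimum $r_*$, and that $V''(r_*)>0$. By Laplace's method, $c^2$ and $c_\infty^2$ both tend to $V''(r_*)$ as $T\to0$. By \eqref{theta}, the error in \eqref{langevin} then vanishes relative to the noise. The limit $M\to\infty$ is taken first, so this is not a regime in which the bath trajectories stay close to harmonic ones.

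If $V$ is even, $F_0-c^2h_0$ is orthogonal in $\KK$ to the stretch, the momentum and the energy. The unproved hypothesis that these three span $\QQ$ would therefore give $\vartheta=0$ at every temperature.
\end{remark}

\section{Proofs}\label{sec_proofs}

\subsection{A position for observables}
Let $N_n\ge0$ be the self-adjoint operator on $L^2(\mu)$ that acts in the variable $z_n$ and has the form $\E|\nabla_nf|^2$. The form
\[
\mathcal E(f):=\sum_{n\in\Z}e^{2n}\,\E|\nabla_nf|^2,
\]
with its maximal domain, is closed and densely defined. Let $N$ be its operator.

Since $\mu$ is a product measure in the $z_n$, the projections $\E_\ell$ and $\E[\,\cdot\,|\,m]$ commute with every $N_n$, and hence with $N$. In particular $N$ restricts to $\HH$, and $\E_\ell f\to f$ in the form norm. Let $\mathcal C$ be the set of bounded functions of $m$ and finitely many $z_n$ that are $C^1$ in $z$ with bounded gradient. It follows that $\mathcal C$ is a form core. On $\HH$, define the spectral projections
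\[
\Pi_n:=1_{[e^n,e^{n+1})}(N^{1/2}),\qquad n\in\Z .
\]

\begin{lemma}\label{lem_band}
The projections $\Pi_n$ commute with $\E_\ell$ and with complex conjugation. They satisfy $\sum_n\Pi_n=I$ and $S\Pi_nS^{-1}=\Pi_{n+1}$. Every local observable $f$ satisfies $\|\Pi_nf\|\le C_fe^{-|n|}$. There is a constant $C_*$ such that
\begin{equation}\label{band}
\|\Pi_nU_t\Pi_{n'}\|\le e^{1+C_*|t|-|n-n'|}\qquad\text{for all }n,n'\in\Z,\ t\in\R .
\end{equation}
\end{lemma}

\begin{proof}
The commutation properties are inherited from $N$. The Poincar\'e inequality \eqref{poincare}, applied to the product of the sites $|n|\le\ell$, gives
\begin{equation}\label{gap}
N\ge C_P^{-1}e^{-2\ell}\qquad\text{on }\E_\ell\HH .
\end{equation}
Thus $N$ is injective on $\HH$, which means that $\sum_n\Pi_n=I$. The identity $\mathcal E(Sf)=e^2\mathcal E(f)$ gives $S\Pi_nS^{-1}=\Pi_{n+1}$. For a local observable $f$, \eqref{gap} shows that $\Pi_nf=0$ when $n$ is sufficiently negative, while $\|\Pi_nf\|\le e^{-n}\mathcal E(f)^{1/2}$ for all $n$.

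It remains to prove \eqref{band}. By (A1) and (A2), a tangent vector $\xi$ transported by the truncated flow $\Phi^\ell_t$ satisfies
\[
|\dot\xi_n|\le K\big(|\xi_{n-1}|+|\xi_n|+|\xi_{n+1}|\big),
\]
where $K$ does not depend on $\ell$, the masses or the trajectory. Hence the norm $(\sum_ne^{-2n}|\xi_n|^2)^{1/2}$ grows by at most the factor $e^{C_*|t|}$, with $C_*:=K(1+e+e^{-1})$. By duality, every $f\in\mathcal C$ satisfies the pointwise bound
\[
\sum_ne^{2n}|\nabla_n(f\circ\Phi^\ell_t)|^2\le e^{2C_*|t|}\Big(\sum_ne^{2n}|\nabla_nf|^2\Big)\circ\Phi_t^\ell .
\]
Since $\Phi_t^\ell$ preserves $\mu$, we obtain $\mathcal E(f\circ\Phi_t^\ell)\le e^{2C_*|t|}\mathcal E(f)$. Now $f\circ\Phi_t^\ell\to U_tf$ in $L^2$, and a closed form is lower semicontinuous. Therefore
\[
\|N^{1/2}U_tf\|\le e^{C_*|t|}\|N^{1/2}f\| ,
\]
first on the core $\mathcal C$ and then on the whole form domain. It follows that
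\[
\|\Pi_nU_t\Pi_{n'}\|\le e^{-n}\|N^{1/2}U_t\Pi_{n'}\|\le e^{-n}e^{C_*|t|}e^{n'+1}.
\]
This is \eqref{band} for $n\ge n'$. The case $n<n'$ follows by taking adjoints, because $U_t^*=U_{-t}$.
\end{proof}

\subsection{The evolution at wave number $k$}\label{sec_bloch}
Every $f\in\HH$ has the orthogonal expansion $f=\sum_nS^nf_n$, with $f_n:=S^{-n}\Pi_nf\in\Pi_0\HH$. Define
\[
\hat f(k):=\sum_ne^{-ikn}f_n .
\]
Then
\begin{equation}\label{parseval}
\|f\|^2=\int_{-\pi}^\pi\|\hat f(k)\|^2\frac{dk}{2\pi},\qquad\widehat{Sf}(k)=e^{-ik}\hat f(k).
\end{equation}
Since $U_t$ commutes with $S$, it acts on the sequence $(f_n)$ by convolution with the operators $u_t(n):=S^{-n}\Pi_nU_t|_{\Pi_0\HH}$. Hence
\[
\widehat{U_tf}(k)=\hat U_t(k)\hat f(k),\qquad\hat U_t(k):=\sum_ne^{-ikn}u_t(n).
\]
By \eqref{band}, this series converges in operator norm for $|\operatorname{Im}k|<1$, locally uniformly in $t$ and $k$. So $\hat U_t(k)$ is analytic in $k$. It is a strongly continuous unitary group in $t$ for {\it every} real $k$, and in particular for $k=0$.

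For local observables, $\hat f$ is analytic by Lemma \ref{lem_band}, and rearranging absolutely convergent sums gives
\[
\sum_n\E[\bar f\,S^nU_tg]=\langle\hat f(0),\hat U_t(0)\hat g(0)\rangle .
\]
Thus $f\mapsto\hat f(0)$ is isometric for the inner product \eqref{K_inner}. Its range is dense in $\Pi_0\HH$. Indeed, if $g\in\Pi_0\HH$, then $\E_\ell g$ is a local observable in $\Pi_0\HH$, it equals its own transform, and it tends to $g$. From now on we identify
\[
\KK=\Pi_0\HH,\qquad\hat U_t=\hat U_t(0),
\]
which justifies \eqref{K_group}. A local observable $f$, regarded as an element of $\KK$, means $\hat f(0)$.

\subsection{The velocity operator}
Let $B_t:=-\sum_nn\,u_t(n)$. For real $k$ and $|t|\le R$, \eqref{band} gives
\begin{equation}\label{taylor}
\|B_t\|\le C_R,\qquad\|\hat U_t(k)-\hat U_t-ikB_t\|\le C_Rk^2 .
\end{equation}
Differentiating $\hat U_1(k)^*\hat U_1(k)=I$ at $k=0$ shows that $\hat U_1^*B_1$ is self-adjoint. Since $P\hat U_1^*=P$, the operator
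\[
A:=PB_1|_\QQ
\]
is bounded and self-adjoint. It commutes with complex conjugation. The next lemma is an averaging argument of a standard type, cf.\ Ref.~\cite{Ku}. It applies here because \eqref{taylor} holds in operator norm.

\begin{lemma}\label{lem_avg}
For $Q\in\QQ$ and $\kappa,\tau\in\R$,
\[
\lim_{\eps\to0}\big\|\hat U_{\tau/\eps}(\eps\kappa)Q-e^{i\kappa\tau A}Q\big\|=0 .
\]
\end{lemma}

\begin{proof}
The group law gives $B_{t+s}=B_t\hat U_s+\hat U_tB_s$. For a positive integer $R$ we therefore have $B_RQ=\sum_{l=0}^{R-1}\hat U_lB_1Q$. By the mean ergodic theorem, $R^{-1}B_RQ\to P_1B_1Q$, where $P_1$ projects onto the fixed space of $\hat U_1$.

Writing $B_{1+s}Q$ in two ways gives $(\hat U_s-I)B_1Q=(\hat U_1-I)B_sQ$. Applying $P_1$ shows that $P_1B_1Q$ is fixed by every $\hat U_s$. It thus equals $PB_1Q=AQ$. The operators $R^{-1}B_R|_\QQ$ are uniformly bounded, so
\begin{equation}\label{BR}
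R^{-1}B_RQ\to AQ\qquad\text{uniformly on compact subsets of }\QQ .
\end{equation}

Let $\tau\ge0$ and $k=\eps\kappa$. Write $\tau/\eps=lR+s$ with an integer $l$ and $0\le s<R$. Let $\Gamma$ be the compact set $\{e^{i\sigma A}Q:|\sigma|\le|\kappa|\tau\}$. For $Q'\in\Gamma$, \eqref{taylor} gives
\[
\|(\hat U_R(k)-e^{ikRA})Q'\|\le|k|R\,\|(R^{-1}B_R-A)Q'\|+C_{R,Q}\,k^2 .
\]
Add these bounds over the $l$ steps, using that $\hat U_R(k)$ is unitary. We have $l|k|R\le|\kappa|\tau$ and $lk^2\to0$. The remaining time $s$ contributes $\mathcal O(k)$, because $\hat U_sQ'=Q'$. Hence
\[
\limsup_{\eps\to0}\big\|\hat U_{\tau/\eps}(\eps\kappa)Q-e^{i\kappa\tau A}Q\big\|\le|\kappa|\tau\sup_{Q'\in\Gamma}\|(R^{-1}B_R-A)Q'\| .
\]
By \eqref{BR} the right side tends to zero as $R\to\infty$. The case $\tau<0$ follows by applying the result, with time $-\tau$, to $e^{i\kappa\tau A}Q$.
\end{proof}

\subsection{A central limit theorem in space}
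For $G\in L^2(\R;\KK)$, let $\mathcal FG(\kappa):=\int e^{-i\kappa y}G(y)\,dy$. We say that a family $f_\eps\in\HH$ has the {\it profile} $G$ if
\[
\eps^{1/2}\hat f_\eps(\eps\kappa)\,1_{|\kappa|\le\pi/\eps}\to\mathcal FG(\kappa)\qquad\text{in }L^2\big(\R,\tfrac{d\kappa}{2\pi};\KK\big).
\]
Profiles depend linearly on the family. By \eqref{parseval}, inner products of families converge to the inner products of their profiles.

We shall use one elementary fact. If $w$ has compact support and bounded variation, then
\begin{equation}\label{riemann}
\begin{split}
&w_\eps(\kappa):=\eps\sum_ne^{-i\eps\kappa n}w(\eps n)\to\mathcal Fw(\kappa),\\
&|w_\eps(\kappa)|\le\frac{C_w}{1+|\kappa|}\quad\text{for }|\kappa|\le\pi/\eps .
\end{split}
\end{equation}
The bound follows by summation by parts, and $C_w$ depends only on the variation of $w$ and the length of its support.

\begin{lemma}\label{lem_clt}
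If real functions $f_\eps\in\HH$ have the profile $G$, then
\[
\E[e^{if_\eps}\,|\,m]\to e^{-\|G\|^2/2}\qquad\text{in }L^1(\mu).
\]
\end{lemma}

\begin{proof}
The profile $G$ is real. It can be approximated in $L^2(\R;\KK)$ by compactly supported step functions $g$ whose values are real local observables in $\Pi_0\HH$. By \eqref{riemann}, the family
\[
g_\eps:=\eps^{1/2}\sum_nS^ng(\eps n)
\]
has the profile $g$. Hence $\|f_\eps-g_\eps\|\to\|G-g\|$, and it suffices to prove the lemma for $g_\eps$.

Given the masses, the terms of $g_\eps$ are centred and $2\ell$-dependent for a fixed $\ell$. Apply the ergodic theorem for the masses on each interval where $g$ is constant. It shows that, almost surely, the conditional variance of $g_\eps$ tends to $\|g\|^2$, the sum of the conditional variances of the terms stays bounded, and Lindeberg's condition holds. The central limit theorem for finitely dependent arrays \cite{Or} now gives $\E[e^{ig_\eps}\,|\,m]\to e^{-\|g\|^2/2}$ almost surely.
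\end{proof}

By linearity, finitely many real families with profiles are jointly Gaussian in the limit. The same holds after conditioning on an event that depends only on the masses.

\subsection{Proof of Theorem \ref{thm_bm}}\label{sec_proof_bm}
Fix a unit vector $e\in\R^d$ and define the local observables
\[
h:=e\cdot(r_0-\E[r_0]),\qquad j:=e\cdot p_0/m_0 .
\]
The displacement is $Z_t:=e\cdot(X_0^t-X_0^0)=\int_0^tU_sj\,ds$.

{\it The profile of the displacement.} Since $r_0=X_0-X_{-1}$, we have $U_th-h=(I-S^{-1})Z_t$. In transformed form,
\begin{equation}\label{cons}
\begin{split}
&(\hat U_t(k)-I)\hat h(k)=(1-e^{ik})\hat Z_t(k),\\
&\hat Z_t(k)=\int_0^t\hat U_s(k)\hat j(k)\,ds .
\end{split}
\end{equation}
Both sides are continuous in $k$, and $k=0$ shows that $h\in\QQ$. The two identities give
\[
\|\eps\hat Z_{\tau/\eps}(\eps\kappa)\|\le C\min(\tau,|\kappa|^{-1})\qquad\text{for }|\kappa|\le\pi/\eps .
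\]
For $\kappa\ne0$, the first identity and Lemma \ref{lem_avg} give
\[
\eps\hat Z_{\tau/\eps}(\eps\kappa)\to\frac{e^{i\kappa\tau A}-I}{-i\kappa}\,h .
\]
Let $\chi_a:=1_{(0,-a)}$ for $a\le0$ and $\chi_a:=-1_{(-a,0)}$ for $a>0$, so that $\mathcal F\chi_a(\kappa)=(e^{i\kappa a}-1)/(-i\kappa)$. By dominated convergence, $e\cdot X_\eps^\tau=\eps^{1/2}Z_{\tau/\eps}$ has the profile
\begin{equation}\label{profile}
G^\tau(y)=\int\chi_{u\tau}(y)\,\Theta(du)h ,
\end{equation}
where $\Theta$ is the spectral measure of $A$. This is the anharmonic form of \eqref{string}.

We have $\int\chi_{u\tau}\chi_{u\sigma}\,dy=|u|\min(\tau,\sigma)$. If $h'$ is the stretch in another direction $e'$, then
\[
\E\big[(e\cdot X_\eps^\tau)(e'\cdot X_\eps^\sigma)\big]\to\min(\tau,\sigma)\,\langle h,|A|h'\rangle_\KK .
\]
This proves that $D$ exists and is given by \eqref{D_formula}. By Lemma \ref{lem_clt}, the finite dimensional distributions converge to those of $(2D)^{1/2}W$, with or without conditioning.

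{\it Tightness.} For every integer $\ell\ge1$,
\[
X_0=\frac1\ell\sum_{n=0}^{\ell-1}X_n-\sum_{n=1}^{\ell-1}\Big(1-\frac n\ell\Big)r_n .
\]
At each fixed time, given the masses, the velocities are independent and centred, and the bonds are independent. Stationarity and Minkowski's inequality therefore give
\[
\|Z_t\|_{L^4}\le Ct\,\ell^{-1/2}+C(\ell-1)^{1/2}.
\]
The choice $\ell=\lceil t\rceil$ yields $\E[Z_t^4]\le Ct^2$ for all $t>0$. Hence $\E|X_\eps^\tau-X_\eps^\sigma|^4\le C|\tau-\sigma|^2$, and Kolmogorov's criterion gives tightness. Conditioning changes only the constant.

{\it The bounds on $D$.} Differentiate \eqref{cons} at $k=0$, with $t=1$, and apply $P$. This gives $Ah=-Pj$. The momentum $q:=e\cdot p_0$ satisfies
\[
U_tq-q=(S-I)\int_0^tU_s(e\cdot F_0)\,ds .
\]
The same argument gives $q\in\QQ$ and $Aq=-P(e\cdot F_0)$.

Next we show that $Pj=q/\bar m$. For a bounded function $a$ of the masses,
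\[
U_1(ah)-ah=\int_0^1U_s(aj-aS^{-1}j)\,ds .
\]
The shift acts trivially at $k=0$, so $P\big((a-Sa)j\big)=0$. By ergodicity, the functions $a-Sa$ are dense among the mean zero $L^2$ functions of the masses. Moreover $\|aj\|_\KK\le C\|a\|_{L^2}$. Hence $P\big((m_0-\bar m)j\big)=0$, as claimed.

Put $\alpha_l:=\langle h,|A|^lh\rangle_\KK$. Since $\|q\|_\KK^2=T\bar m$, we have shown that
\[
\alpha_0=\Var(e\cdot r_0),\qquad\alpha_2=\frac T{\bar m},\qquad\alpha_4=\frac{\|P(e\cdot F_0)\|_\KK^2}{\bar m^2}\le\frac{\E[(e\cdot F_0)^2]}{\bar m^2}.
\]
H\"older's inequality gives
\begin{equation}\label{holder}
\alpha_2^{3/2}\alpha_4^{-1/2}\le\alpha_1\le(\alpha_0\alpha_2)^{1/2}.
\end{equation}
Since $\alpha_1=2\,e\cdot De$, this proves \eqref{D_bounds}.\qed

\subsection{Proof of Theorem \ref{thm_einstein}}
We use a change of measure, as Lebowitz and Rost \cite{LR} do for stochastic dynamics. By \eqref{riemann}, the family $\Lambda_\eps$ in \eqref{tilt} has the profile
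\[
(2T)^{-1}\operatorname{sgn}(y)\,1_{|y|<L}\;b\cdot(r_0-\E[r_0]).
\]
By Lemma \ref{lem_clt} and tightness, $(\Lambda_\eps,X_\eps)$ converges under $\mu$ to a jointly Gaussian pair.

Let $L\ge\|A\|\mathcal T$. For $u$ in the spectrum of $A$ and $\tau\le\mathcal T$, we have $\int_{-L}^L\chi_{u\tau}(y)\operatorname{sgn}(y)\,dy=|u|\tau$. By \eqref{profile}, the limiting covariance of $\Lambda_\eps$ and $X_\eps^\tau$ is therefore $T^{-1}Db\,\tau$.

The variable $\Lambda_\eps$ is a sum of $\mathcal O(1/\eps)$ independent centred terms of size $\eps^{1/2}$ with exponential tails. Hence $\E[e^{2\Lambda_\eps}]$ stays bounded, and $e^{\Lambda_\eps}$ is uniformly integrable. The limit law of $X_\eps$ under $\mu_\eps$ is thus the exponential tilt of the Gaussian limit. Such a tilt shifts the mean by the covariance just computed and leaves the covariance of the process unchanged.\qed

\subsection{Proof of Theorem \ref{thm_euler}}
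Let $\varphi_\eps(\kappa,\tau)$ be the Riemann sum \eqref{riemann} of $\varphi(\cdot,\tau)$. Then
\[
\eps^{1/2}\widehat{Y_\eps(f,\varphi)}(\eps\kappa)=\int\varphi_\eps(\kappa,\tau)\,\hat U_{\tau/\eps}(\eps\kappa)\hat f(\eps\kappa)\,d\tau .
\]
This is bounded by $C/(1+|\kappa|)$ for $|\kappa|\le\pi/\eps$, so it suffices to find its limit for fixed $\kappa$. We may replace $\varphi_\eps$ by $\mathcal F\varphi$, and $\hat f(\eps\kappa)$ by $Pf+(I-P)f$.

The vectors $(\hat U_s-I)w$, with $w\in\KK$ and $s\in\R$, span a dense subspace of $\QQ^\perp$. By \eqref{taylor},
\[
\hat U_{\tau/\eps}(\eps\kappa)(\hat U_s-I)w=\big(\hat U_{(\tau+\eps s)/\eps}(\eps\kappa)-\hat U_{\tau/\eps}(\eps\kappa)\big)w+\mathcal O(\eps).
\]
After a shift of $\tau$ in the first term, the integral against $\mathcal F\varphi(\kappa,\tau)$ is seen to be $\mathcal O(\eps)$. Thus $(I-P)f$ contributes nothing in the limit.

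By Lemma \ref{lem_avg}, the contribution of $Pf$ tends to $\int\mathcal F\varphi(\kappa,\tau)e^{i\kappa\tau A}Pf\,d\tau$. Therefore $Y_\eps(f,\varphi)$ has the profile
\[
y\mapsto\int\varphi^u(y)\,\Theta(du)Pf .
\]
Lemma \ref{lem_clt} gives the Gaussian limit with covariance \eqref{cov}. Formula \eqref{D_formula} was proved in Section \ref{sec_proof_bm}.\qed

\subsection{Proof of Theorem \ref{thm_langevin}}
Let $\eps:=1/M$ and $\tau>0$. In this proof $\|\cdot\|$ is the $L^2$ norm and $C$ is an absolute constant.

{\it The incoming wave.} For the right half of the chain, define
\[
\begin{split}
&a_n:=p_n+ch_n,\qquad g_n:=F_{n+1}-c^2h_n\qquad(n\ge1),\\
&j_n:=F_{n+1}+c\dot X_n\qquad(n\ge0).
\end{split}
\]
For $n\ge1$ the equations of motion give
\begin{equation}\label{wave}
\dot a_n=j_n-j_{n-1},\qquad j_n=ca_n+g_n .
\end{equation}
At each fixed time, each of the sequences $(a_n)$, $(j_n)$ and $(g_n)$, $n\ge1$, is independent and centred. Moreover $\|a_n\|^2=2T$ and $\|j_n\|^2\le2Tc_\infty^2$.

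Let $I(t):=\int_0^tj_0^s\,ds$. By \eqref{wave},
\[
\frac d{dt}\sum_{n=1}^\ell\Big(1-\frac{n-1}\ell\Big)a_n=-j_0+\frac1\ell\sum_{n=1}^\ell j_n .
\]
Taking $\ell=\lceil c_\infty|t-s|\rceil$ and using stationarity, we obtain
\begin{equation}\label{apriori}
\|I(t)-I(s)\|^2\le CT\,(c_\infty|t-s|+1).
\end{equation}

Let $0<\eta\le c\tau$. Choose a smooth nonincreasing function $\varphi$ that equals $1$ on $(-\infty,c\tau]$, vanishes on $[c\tau+\eta,\infty)$, and has $\int\varphi'^2\le C/\eta$. Differentiate $\sum_{n\ge1}\varphi(\eps(n+ct))\,a_n^t$, use \eqref{wave}, sum by parts and integrate over $t\ge0$. The result is
\begin{equation}\label{balance}
\begin{split}
\eps^{1/2}\int_0^\infty\varphi(\eps(1+ct))\,j_0^t\,dt&=\eps^{1/2}\sum_{n\ge1}\varphi(\eps n)\,a_n^0-\Delta_\eps+\mathcal O(\eps),\\
\Delta_\eps&:=\eps^{3/2}\int_0^\infty\sum_{n\ge1}\varphi'(\eps(n+ct))\,g_n^t\,dt .
\end{split}
\end{equation}
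The term $\mathcal O(\eps)$, in $L^2$, is the Taylor remainder. It involves $\mathcal O(1/\eps)$ orthogonal terms with coefficients $\mathcal O(\eps^{5/2})$, integrated over a time at most $2\tau/\eps$.

Integration by parts shows that the left side of \eqref{balance} is an average of $\eps^{1/2}I(t)$ over times with $|t-\tau/\eps|\le(\eta/\eps+1)/c$. By \eqref{apriori}, it differs from $\eps^{1/2}I(\tau/\eps)$ by at most $C(Tc_\infty\eta/c)^{1/2}+o(1)$. The first term on the right differs from $\eps^{1/2}\sum_{1\le n\le c\tau/\eps}a_n^0$ by at most $C(T\eta)^{1/2}+o(1)$.

{\it The nonlinear part of the current.} We claim that
\begin{equation}\label{defect}
\limsup_{\eps\to0}\|\Delta_\eps\|\le C\tau\eta^{-1/2}\,\vartheta\,c_\infty T^{1/2}.
\end{equation}
Divide $[0,2\tau/\eps]$ into intervals of a fixed length $R$, and freeze the argument of $\varphi'$ on each of them. This costs $\mathcal O(\eps R)$. By stationarity, the contribution of one interval has the same norm as
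\begin{equation}\label{block}
\eps^{3/2}\sum_nw(\eps n)\int_0^Rg_n^t\,dt,\qquad w(y):=\varphi'(y+y_0)1_{y>0},
\end{equation}
for some $y_0$.

Compare the system with the stationary chain of unit masses that has the same initial $z_n$. The two systems have the same equations for $n\ge2$. The $L^2$ distances $d_n(t)$ between their variables $z_n$ are bounded uniformly in $M$, by stationarity, and for $n\ge2$ they satisfy
\[
d_n(t)\le K\int_0^t(d_{n-1}+d_n+d_{n+1})\,ds .
\]
Iteration gives $d_n(t)=\mathcal O\big((3Kt)^{n-1}/(n-1)!\big)$. Replacing the dynamics in \eqref{block} by that of the uniform chain therefore costs $\mathcal O(\eps^{3/2})$ for each interval, and $\mathcal O(\eps^{1/2})$ in total.

For the uniform chain, put $f:=R^{-1}\int_0^RU_t(F_1-c^2h_0)\,dt$. By \eqref{parseval} and \eqref{riemann}, uniformly in $y_0$,
\[
\begin{split}
\Big\|\eps^{1/2}\sum_nw(\eps n)S^nf\Big\|^2&=\int_{|\kappa|\le\pi/\eps}|w_\eps(\kappa)|^2\|\hat f(\eps\kappa)\|^2\frac{d\kappa}{2\pi}\\
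&\le\frac C\eta\|\hat f(0)\|^2+o(1).
\end{split}
\]
Adding over the intervals gives $\limsup\|\Delta_\eps\|\le C\tau\eta^{-1/2}\|\hat f(0)\|$. As $R\to\infty$, the mean ergodic theorem gives $\|\hat f(0)\|\to\vartheta c_\infty T^{1/2}$. This proves \eqref{defect}.

{\it Conclusion.} Choose $\eta=c\tau\vartheta$, or let $\eta\to0$ if $\vartheta=0$. We obtain
\[
\limsup_{\eps\to0}\eps^{1/2}\Big\|\int_0^{\tau/\eps}(F_1+c\dot X_0)\,dt-\sum_{1\le n\le c\tau/\eps}a_n^0\Big\|\le C\frac{c_\infty}c(\vartheta cT\tau)^{1/2}.
\]
The reflection $X_n\mapsto-X_{-n}$ gives the same bound with $F_0-c\dot X_0$ in place of $F_1+c\dot X_0$, and with $\tilde a_n:=-p_{-n}+ch_{1-n}$ in place of $a_n$. The force from the chain on the heavy nucleus is
\[
F_1-F_0=(F_1+c\dot X_0)-(F_0-c\dot X_0)-2c\dot X_0 .
\]
Hence \eqref{langevin} and \eqref{langevin_error} hold with
\[
(2\gamma T)^{1/2}W_M^\tau:=\eps^{1/2}\sum_{1\le n\le c\tau/\eps}(a_n^0-\tilde a_n^0).
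\]
The summands are independent and identically distributed, with variance $4T$, and they are independent of $(\bar X^0,\bar p^0)$. By Donsker's theorem, $W_M$ converges to a standard Wiener process.

Finally, let $\vartheta=0$. Then $\|\mathcal R_M^\tau\|\to0$ for each $\tau$, and by \eqref{apriori} these norms are uniformly bounded on bounded time intervals. Since $\lambda'$ is Lipschitz, Gronwall's inequality shows that $(\bar X^\tau,\bar p^\tau)$ differs by $o(1)$ in $L^2$ from the solution of \eqref{langevin} without remainder. That solution depends continuously on $W_M$, so it converges in law to the Langevin dynamics. Moreover $PF_0=c^2h_0$, so $\alpha_4=c^2T$ and both bounds in \eqref{holder} equal $T/c$. Thus $D=T/(2c)=T/\gamma$.\qed

\end{document}
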